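\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}

\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\coker}{\operatorname{Coker}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Map}{\operatorname{Map}}
\renewcommand{\ker}{\operatorname{Ker}}
\renewcommand{\hom}{\operatorname{Hom}}
\newcommand{\ltensor}{\otimes^{\mathbf L}}
\newcommand{\GP}{\mathbb{G}\mathsf{P}^{\mathrm f}}
\newcommand{\XXX}{\mathfrak{X}}
\newcommand{\YYY}{\mathfrak{Y}}
\newcommand{\mmm}{\mathfrak{m}}
\newcommand{\ppp}{\mathfrak{p}}
\newcommand{\qqq}{\mathfrak{q}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
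\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\theenumi}{\roman{enumi}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}

\title{Intersection multiplicities and rational smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In prime characteristic, Serre's vanishing theorem for intersection
multiplicities holds at a point of a Schubert variety or a toric variety
exactly when the point is rationally smooth. This is deduced from a
computation of the Grothendieck space of perfect complexes with finite length
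homology over a large class of singularities that need not be isolated.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative noetherian local ring with maximal ideal $\mmm$.
Suppose that $X$ is a perfect complex, that $Y$ is a complex with finitely
generated total homology, and that their supports meet only in $\mmm$. The
Euler characteristic of $X\ltensor_RY$ is then the intersection multiplicity
$\chi(X,Y)$ of Serre~\cite{serre}. Following Frankild and
Halvorsen~\cite{FH}, we say that $R$ \emph{satisfies vanishing} if
\[
\dim(\supp X)+\dim(\supp Y)<\dim R\quad\Longrightarrow\quad\chi(X,Y)=0
\]
for all such pairs. Regular rings have this property, by the work of Serre,
Roberts~\cite{roberts}, and Gillet and Soul\'e~\cite{GS}. The cone over
$\PP^1\times\PP^1$ does not, by the example of Dutta, Hochster and
McLaughlin~\cite{DHM}. Building on work of Ma~\cite{ma}, KC~\cite{KC} recently
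showed that it does not help, in general, to require that both complexes be
perfect. Vanishing is therefore a property of the singularity, and one would
like to know which singularities have it.

Frankild and Halvorsen approach this question through \emph{Grothendieck
spaces}, and they prove that $R$ satisfies vanishing if and only if the
elements of these spaces are self-dual. In characteristic $p$, the space
$\GP(\mmm)$ attached to perfect complexes with finite length homology is a
direct sum of eigenspaces $\GP(\mmm)^{(i)}$ for the Frobenius functor, and
those with $i>0$ obstruct vanishing; see also~\cite{halvorsen}. To apply such
criteria to a given ring, one must know which perfect complexes exist over it.
Roberts and Srinivas~\cite{RS} and Kurano~\cite{kurano} answered this for cones
over smooth projective varieties, and Dao and Kurano~\cite{DK} did so for
three-dimensional isolated hypersurface singularities that admit a resolution.
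These results concern isolated singularities.

This paper answers the question for a large class of rings whose singular
locus may be large and itself singular. Call a scheme \emph{linear} if it can
be built from affine spaces by cutting and pasting. If $R$ is the completed
local ring at the vertex of a $d$-dimensional linear cone $S$ over a finite
field, then (see Theorem~\ref{duality} and Corollary~\ref{grotspace})
\[
\GP(\mmm)^{(i)}\cong\hom_\QQ(A_{d-i}(S),\QQ),
\]
where $A_j(S)$ is the rational Chow group. In particular, every non-zero
rational cycle class on $S$ is detected by a perfect complex with finite length
homology. For a variety whose transversal singularities are linear cones, this
leads to a characterization of the points that satisfy vanishing, in terms of
Chow groups and in terms of numbers of rational points (see
Theorem~\ref{main}).

The principal application is to the Schubert varieties $\cX_w$ of a split
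reductive group, over any field of characteristic $p$. If $R$ is the local
ring of $\cX_w$ at a point of the cell indexed by $x$, and $P_{x,w}$ is the
Kazhdan--Lusztig polynomial, then (see Theorem~\ref{schubert})
\[
R\text{ satisfies vanishing}\iff P_{x,w}=1 .
\]
The condition on the right says that the point is rationally smooth. At
\emph{every} other point there is a module of finite length and finite
projective dimension with a negative intersection multiplicity. The example
of~\cite{DHM} is the case of the smallest singular Schubert variety in a
Grassmannian. At the most singular point of $\cX_w$, the space $\GP(\mmm)$ is
the socle of the cohomology ring of $\cX_w$ (see Theorem~\ref{socle}).
Likewise, a normal toric singularity of characteristic $p$ satisfies vanishing
if and only if it is simplicial (see Theorem~\ref{toric}).

The idea of producing perfect complexes from Thomason's localization sequence
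is that of Roberts and Srinivas, and the eigenvalue argument in
Proposition~\ref{poincarevan} is that of Gillet and Soul\'e. Linear schemes
were studied by Jannsen~\cite{jannsen} and Totaro~\cite{totaro}, and
Proposition~\ref{phi} is a version for perfect complexes of the duality
theorems of Totaro and of Anderson and Payne~\cite{AP} for operational
theories. It is related to the semisimplicity of rational Tate motives over a
finite field, which Soergel and Wendt~\cite{SW} use on flag varieties. Cones
with trivial rational Chow groups were studied by Gonzales~\cite{gonzales} as
an analogue of rationally smooth points.

We do not characterize vanishing for arbitrary local rings, and our
construction of perfect complexes requires prime characteristic. Some
restriction on the singularities seems unavoidable at present: for cones over
arbitrary smooth projective varieties over a finite field, the detection of
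cycle classes by perfect complexes is equivalent to a conjecture of Beilinson
(see Proposition~\ref{beilinson}).

\section*{Notation}

We fix a prime $p$ and a finite field $k$ with $q$ elements and characteristic
$p$. Rings are commutative and noetherian, and schemes are noetherian and
separated over $\FF_p$. The letter $R$ denotes a local ring of characteristic
$p$ with maximal ideal $\mmm$. Modules are finitely generated. For a
$k$-scheme $W$ and a field $\kappa\supseteq k$, we write $W_\kappa$ for the base
change. \emph{All $K$-theory spectra, $K$-groups and Chow groups are tensored
with $\QQ$.}

\section{$K$-theory}

This section collects the facts from $K$-theory that will be used, and it
introduces a form of Poincar\'e duality for local rings.

\subsection{$K$-theory and $G$-theory}
Let $Z$ be a closed subset of a scheme $W$. We write $K^Z(W)$ for the
non-connective $K$-theory spectrum of perfect complexes on $W$ supported in
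$Z$, and we set $K(W)=K^W(W)$. The $K$-theory spectrum of coherent sheaves on
$W$ is denoted $G(W)$. Its homotopy groups $G_n(W)$ vanish for $n<0$. Since we
work rationally, spectra may be thought of as complexes of $\QQ$-vector spaces.
By d\'evissage, $G(Z)$ is the $K$-theory of coherent sheaves on $W$ supported
in $Z$, so there is a forgetful map
\[
\epsilon\colon K^Z(W)\longrightarrow G(Z).
\]

\subsection{Standard properties}\label{standard}
The following results will be used freely.
\begin{itemize}
\item For closed subsets $Z'\subseteq Z$ of $W$ there are compatible fibre
sequences
\begin{gather*}
K^{Z'}(W)\to K^Z(W)\to K^{Z\setminus Z'}(W\setminus Z'),\\
G(Z')\to G(Z)\to G(Z\setminus Z').
\end{gather*}
The spectrum $K^Z(W)$ depends only on a neighbourhood of $Z$, and
$K^\mmm(R)\simeq K^\mmm(\widehat R)$. Both theories commute with passage to the
local ring at a point, viewed as a limit of affine neighbourhoods.
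See~\cite{quillenK} and~\cite[Section~7]{TT}.
\item $G$-theory is homotopy invariant, and both theories satisfy the
projective bundle formula~\cite{quillenK,TT}.
\item For $W$ of finite type over a field, the dimension filtration on $G_0(W)$
has the Chow groups $A_j(W)$ as its quotients~\cite[Chapter~18]{fulton}. If the
field is finite, push-forward along the $p^e$-th power Frobenius preserves the
filtration and acts on $A_j(W)$ by $p^{ej}$.
\end{itemize}

\subsection{Prime characteristic}\label{charp}
Three further results depend on the characteristic.
\begin{itemize}
\item By Quillen's computation~\cite{quillenF}, $K(\kappa)\simeq\QQ$ for every
field $\kappa$ algebraic over $\FF_p$.
\item On $\FF_p$-schemes, rational $K$-theory agrees with Weibel's homotopy
$K$-theory; see~\cite{weibel} and~\cite[9.6]{TT}. Hence $K$ is homotopy
invariant. In particular, $K(\spec A)\simeq K(\spec A_0)$ for a non-negatively
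graded $\FF_p$-algebra $A$.
\item Let $f\colon W'\to W$ be a proper morphism of schemes of finite type over
a field, and suppose that $f$ is an isomorphism outside a closed subscheme $D$
of $W$. The square formed by $f^{-1}D$, $W'$, $D$ and $W$ is called an
\emph{abstract blow-up square}. By a theorem of Cisinski~\cite{cisinski} on
homotopy $K$-theory, $K$ sends it to a cartesian square of spectra.
\end{itemize}

\begin{defi}
The local ring $R$ is \emph{Poincar\'e} if
$\epsilon\colon K^\mmm(R)\to G(R/\mmm)$ is an equivalence. This condition
depends only on the completion of $R$.
\end{defi}

\begin{lemm}\label{global}
If all local rings of a scheme $W$ are Poincar\'e, then
$\epsilon\colon K^Z(W)\to G(Z)$ is an equivalence for every closed subset $Z$
of $W$.
\end{lemm}

\begin{proof}
We use noetherian induction on $Z$. Let $\eta$ be a generic point of $Z$. For
each affine open neighbourhood $U$ of $\eta$, the map $\epsilon$ compares the
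fibre sequences
\[
K^{Z\setminus U}(W)\to K^Z(W)\to K^{Z\cap U}(U)
\quad\text{and}\quad
G(Z\setminus U)\to G(Z)\to G(Z\cap U).
\]
It is an equivalence on the first terms by induction. In the colimit over $U$,
the map on the third terms becomes the map $\epsilon$ for $\OO_{W,\eta}$, which
is an equivalence by assumption.
\end{proof}

\begin{lemm}\label{veronese}
Let $A$ be a finitely generated, non-negatively graded $k$-algebra with
$A_0=k$, and let $A'=\bigoplus_nA_{nN}$ for some $N\geq1$. Then push-forward
$G(\spec A)\to G(\spec A')$ is an equivalence.
\end{lemm}

\begin{proof}
We use noetherian induction on homogeneous ideals, and we may assume that $A$
is reduced and different from $k$. Choose a homogeneous $f\in A'$ of positive
degree such that $A_f$ is a domain with a homogeneous unit $u$ whose degree
generates the group of degrees occurring in $A_f$. With $B=(A_f)_0$, we have
$A_f=B[u^{\pm1}]$ and $A'_f=B[u^{\pm m}]$ for some $m\geq1$. By localization
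and the induction hypothesis for $A/fA$, it suffices to treat the extension
$A'_f\subseteq A_f$. Compare the localization sequences of $B[u]$ and $B[u^m]$
along $u=0$. Push-forward is the identity on the term $G(B)$. On the term
$G(B[u])\simeq G(B)\simeq G(B[u^m])$ it is multiplication by $m$. Both maps are
equivalences, and hence so is the third.
\end{proof}

\section{Intersection multiplicities}

\subsection{Multiplicities and $K$-groups}
Let $\XXX$ and $\YYY$ be closed subsets of $\spec R$ that meet only in $\mmm$.
The derived tensor product and the Euler characteristic define a pairing
\[
\chi\colon K_0^\XXX(R)\times G_0(\YYY)\longrightarrow G_0(R/\mmm)=\QQ,
\]
whose value on the classes of two complexes is their intersection multiplicity.
If $R$ is Cohen--Macaulay, then $K_0^\mmm(R)$ is spanned by the classes of
modules of finite length and finite projective
dimension~\cite[Proposition~2]{RS}.

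\subsection{Grothendieck spaces}\label{spaces}
The Grothendieck space $\GP(\mmm)$ of~\cite{FH} is the quotient of
$K_0^\mmm(R)$ by the classes that pair to zero with all of $G_0(R)$. Base change
along the Frobenius endomorphism induces operators $F^*$ on the groups
$K_0^\XXX(R)$, and these respect tensor products. If $R$ is complete of
dimension $d$ with perfect residue field, then~\cite[Theorem~6.1]{FH} gives a
decomposition
\[
\GP(\mmm)=\bigoplus_{i\geq0}\GP(\mmm)^{(i)},
\]
where $F^*$ acts on $\GP(\mmm)^{(i)}$ by $p^{d-i}$.

\begin{prop}\label{poincarevan}
If $R$ is Cohen--Macaulay and $R_\ppp$ is Poincar\'e for every prime $\ppp$,
then $R$ satisfies vanishing.
\end{prop}

\begin{proof}
Set $d=\dim R$. Lemma~\ref{global} shows that $K_0^\XXX(R)\cong G_0(\XXX)$ for
every closed set $\XXX$. We claim that
\begin{equation}\label{weights}
\prod_{j=c}^{d}(F^*-p^j)=0\quad\text{on $K_0^\XXX(R)$, whenever $\codim\XXX\geq c$.}
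\end{equation}
For $c>d$, the set $\XXX$ is empty. We proceed by descending induction on $c$.

Let $\ppp\in\XXX$ have height $c$. The Euler characteristic identifies
$K_0^\ppp(R_\ppp)$ with $\QQ$, so this space is spanned by the Koszul complex on
a system of parameters. Replacing the parameters by their $p$-th powers
multiplies the Euler characteristic by $p^c$. Hence $F^*$ acts on
$K_0^\ppp(R_\ppp)$ by $p^c$. For $\alpha\in K_0^\XXX(R)$, the image of
$(F^*-p^c)\alpha$ in $G_0(\XXX)$ therefore has multiplicity zero at every prime
of height $c$. It thus comes from $G_0(\XXX')\cong K_0^{\XXX'}(R)$ for some
closed subset $\XXX'\subseteq\XXX$ of codimension greater than $c$. The
induction hypothesis now gives~\eqref{weights}.

Let $X$ be a perfect complex with support $\XXX$, and let $Y$ be a complex with
finitely generated total homology and support $\YYY$. Assume that
$\XXX\cap\YYY=\{\mmm\}$ and $\dim\XXX+\dim\YYY<d$. Choose
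$\beta\in K_0^\YYY(R)$ with $\epsilon(\beta)=[Y]$. Then $\chi(X,Y)$ is the Euler
characteristic of the product $[X]\cdot\beta\in K_0^\mmm(R)$.
By~\eqref{weights}, this product is a sum of eigenvectors of $F^*$ with
eigenvalues $p^j$, where $j\geq\codim\XXX+\codim\YYY>d$. But $F^*$ acts on
$K_0^\mmm(R)$ by $p^d$, so the product is zero.
\end{proof}

\section{Linear cones}

In this section we compute the $K$-theory of perfect complexes supported at the
vertex of a linear cone. No assumption is made on the singularities of the cone
away from the vertex.

\subsection{Linear schemes}
The class of \emph{linear} schemes is the smallest class of $k$-schemes of
finite type with the following two properties.
\begin{itemize}
\item It contains the empty scheme and every scheme isomorphic to an affine
space $\Aff^n$ with $n\geq0$.
\item If $W'$ is a closed subscheme of $W$, and two of $W$, $W'$ and
$W\setminus W'$ belong to the class, then so does the third.
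\end{itemize}
The product of a linear scheme with $\Aff^1$ or with $\Aff^1\setminus\{0\}$ is
again linear.

For a $k$-scheme $W$ of finite type, let $F_*$ denote push-forward along the
$q$-th power Frobenius. When $\bigoplus_nG_n(W)$ is finite-dimensional, we set
\[
T_e(W)=\sum_n(-1)^n\tr\big(F_*^e\mid G_n(W)\big)\qquad\text{for $e\geq1$.}
\]
The localization sequence shows that $T_e(W)=T_e(W')+T_e(W\setminus W')$ for a
closed subscheme $W'$, whenever two of the three terms are defined.

\begin{lemm}\label{trace}
If $W$ is linear, then $\bigoplus_nG_n(W)$ is finite-dimensional and
$T_e(W)=\#W(\FF_{q^e})$ for all $e\geq1$.
\end{lemm}

\begin{proof}
By additivity it suffices to consider $W=\Aff^n$. In this case $G(W)\simeq\QQ$,
and $F_*$ acts by $q^n$.
\end{proof}

\subsection{The duality map}
Fix a field $\kappa\supseteq k$. For a spectrum $E$, write
$E^\vee=\Map(E,K(\kappa))$ for the mapping spectrum, so that
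\[
\pi_0(E^\vee)=\prod_n\hom_\QQ(\pi_nE,K_n(\kappa)).
\]
Let $Z$ be a proper $k$-scheme. If $X$ is a perfect complex on $Z_\kappa$ and
$\cF$ is a bounded complex of coherent sheaves on $Z$, then
$\mathbf R\Gamma(Z_\kappa,X\ltensor\cF_\kappa)$ is a perfect complex over
$\kappa$. This functor is exact in each variable, so it induces a map
\[
\Phi_Z\colon K(Z_\kappa)\longrightarrow G(Z)^\vee .
\]
By the projection formula and flat base change, $\Phi$ is a natural
transformation of contravariant functors on proper $k$-schemes. Here $K$ is
equipped with pull-backs and $G$ with push-forwards.

\begin{prop}\label{phi}
Let $Z$ be a proper $k$-scheme and $D$ a closed subscheme such that
$Z\setminus D$ is linear. Then $\Phi$ induces an equivalence
\[
\fib\big(K(Z_\kappa)\to K(D_\kappa)\big)\overset{\simeq}{\longrightarrow}
G(Z\setminus D)^\vee .
\]
\end{prop}

\begin{proof}
By localization, $G(Z\setminus D)^\vee$ is the fibre of
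$G(Z)^\vee\to G(D)^\vee$. Let $C(Z)$ be the fibre of $\Phi_Z$, and let $C(Z,D)$
be the fibre of $C(Z)\to C(D)$. We must show that $C(Z,D)=0$.

The source of $\Phi$ sends abstract blow-up squares to cartesian squares
by~\ref{charp}, and the target does so by localization. Hence the same holds
for $C$. In particular, $C$ ignores nilpotent elements. Suppose that a scheme
$W$ is open in two proper schemes $Z_1$ and $Z_2$. Its scheme-theoretic closure
in $Z_1\times Z_2$ maps properly to each $Z_i$, and isomorphically over $W$. It
follows that the equivalence class of $C(Z,D)$ depends only on
$W=Z\setminus D$. We denote it by $C_c(W)$. By Nagata's compactification
theorem, it is defined for every $k$-scheme $W$ of finite type.

If $W'$ is closed in $W=Z\setminus D$, then $W'\cup D$ is closed in $Z$. The
triple $(Z,W'\cup D,D)$ gives a fibre sequence
\[
C_c(W\setminus W')\longrightarrow C_c(W)\longrightarrow C_c(W').
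\]
It therefore suffices to prove that $C_c(\Aff^n)=0$ for all $n$, or that
$C(\PP^n)=0$ for all $n$.

By the projective bundle formula, $K(\PP^n_\kappa)$ is a sum of copies of
$K(\kappa)$ indexed by the sheaves $\OO(i)$ with $0\leq i\leq n$. Since
$K(k)\simeq\QQ$, the spectrum $G(\PP^n)$ is a sum of copies of $\QQ$ indexed by
the sheaves $\OO(-j)$ with $0\leq j\leq n$. In these terms, $\Phi$ is given by
the matrix $\big(\chi(\PP^n,\OO(i-j))\big)$, which is unitriangular.
\end{proof}

\subsection{Cones}
A \emph{cone} is a scheme $S=\spec A$, where $A$ is a finitely generated,
non-negatively graded domain with $A_0=k$. Its \emph{vertex} $o$ is the
irrelevant ideal. We call $S$ \emph{acyclic} if the map $\QQ\to G(S)$ given by
$[\OO_S]$ is an equivalence. Thus $G_0(S)$ is spanned by $[\OO_S]$, and
$G_n(S)=0$ for $n>0$.

We say that $R$ is \emph{modelled on} $S$ if $\widehat R$ is identified with the
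completion of $S_\kappa$ at the vertex, for some field $\kappa\supseteq k$. In
that case $K^\mmm(R)\simeq K^\mmm(\widehat R)\simeq K^o(S_\kappa)$. For
$\alpha\in K_0^\mmm(R)$ and an $A$-module $N$, we write $\chi(\alpha,N)$ for the
intersection multiplicity of $\alpha$ and $\widehat R\otimes_AN$ over
$\widehat R$.

\begin{theo}\label{duality}
Let $R$ be modelled on a linear cone $S$, with residue field $\kappa$. There is
an equivalence
\[
K^\mmm(R)\simeq G(S)^\vee
\]
under which $\epsilon\colon K^\mmm(R)\to K(\kappa)$ is evaluation at
$[\OO_S]$. Moreover, the following hold.
\begin{enumerate}
\item\label{dualityA} Every linear form on $G_0(S)$ equals $\chi(\alpha,-)$ for
some $\alpha\in K_0^\mmm(R)$. If $\kappa$ is algebraic over $k$, then $\alpha$
is unique.
\item\label{dualityB} The ring $R$ is Poincar\'e if and only if $S$ is acyclic.
\end{enumerate}
\end{theo}

\begin{proof}
Adjoin to $A$ a variable $t$ of degree one, and set $Z=\Proj A[t]$. The closed
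subscheme $D=\Proj A$ defined by $t=0$ has complement $S$. The open set
$Z\setminus\{o\}$ is covered by the charts on which some homogeneous element of
$A$ of positive degree is invertible. The substitution $t\mapsto st$ therefore
defines a morphism
\[
(Z\setminus\{o\})\times\Aff^1\longrightarrow Z\setminus\{o\}.
\]
It is the identity for $s=1$ and a retraction onto $D$ for $s=0$. By the
homotopy invariance in~\ref{charp}, restriction is an equivalence
$K(Z_\kappa\setminus\{o\})\simeq K(D_\kappa)$. Localization and
Proposition~\ref{phi} now give
\begin{align*}
K^o(S_\kappa)\simeq K^o(Z_\kappa)
&\simeq\fib\big(K(Z_\kappa)\to K(Z_\kappa\setminus\{o\})\big)\\
&\simeq\fib\big(K(Z_\kappa)\to K(D_\kappa)\big)\simeq G(S)^\vee .
\end{align*}

By construction, this equivalence is compatible with $\Phi_Z$, through the maps
$K^o(Z_\kappa)\to K(Z_\kappa)$ and $G(S)^\vee\to G(Z)^\vee$. Let $\cF$ be a
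coherent sheaf on $Z$. Evaluation at the class of $\cF|_S$ is then the map
$K^o(Z_\kappa)\to K(\kappa)$ induced by
$X\mapsto\mathbf R\Gamma(Z_\kappa,X\ltensor\cF_\kappa)$. For $\cF=\OO_Z$, this
map is $\epsilon$. On $\pi_0$ it is $\chi(-,\cF|_S)$.

Every coherent sheaf on $S$ extends to $Z$. Hence the map
$\alpha\mapsto\chi(\alpha,-)$ is the projection of
\[
K_0^\mmm(R)\cong\prod_n\hom_\QQ(G_n(S),K_n(\kappa))
\]
onto the factor with $n=0$. The other factors vanish when $\kappa$ is algebraic
over $k$. This proves~\eqref{dualityA}.

Let $\widetilde G$ be the cofibre of the map $\QQ\to G(S)$ given by $[\OO_S]$.
The fibre of $\epsilon$ is $\widetilde G^\vee$. Since $\QQ$ is a direct summand
of $K(\kappa)$, this fibre vanishes exactly when $\widetilde G$ does. This
proves~\eqref{dualityB}.
\end{proof}

\begin{coro}\label{grotspace}
Let $S$ be a linear cone of dimension $d$, let $\kappa$ be algebraic over $k$,
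and let $R$ be the completion of $S_\kappa$ at the vertex. Then
$K_0^\mmm(R)=\GP(\mmm)$, and for every $i$,
\[
\GP(\mmm)^{(i)}\cong\hom_\QQ(A_{d-i}(S),\QQ).
\]
\end{coro}

\begin{proof}
By Theorem~\ref{duality}, the pairing between $K_0^\mmm(R)$ and the
finite-dimensional space $G_0(S)$ is perfect. In particular, no non-zero class
in $K_0^\mmm(R)$ pairs to zero with all of $G_0(R)$. Since $\kappa$ is algebraic
over $k$, push-forward along the $p$-th power Frobenius commutes with base
change from $A$ to $R$. By the projection formula, $F^*$ is therefore adjoint to
this push-forward on $G_0(S)$. By~\ref{standard}, the latter operator is
diagonalizable, and its eigenspace for $p^{d-i}$ is isomorphic to $A_{d-i}(S)$.
\end{proof}

\section{Vanishing}

We first study a cone whose punctured spectrum is already known to satisfy
Poincar\'e duality. This is the inductive step in the proof of the main theorem.

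\begin{prop}\label{step}
Let $S$ be a linear cone of dimension $d$, and set $V=S\setminus\{o\}$. Assume
that $\epsilon\colon K(V)\to G(V)$ is an equivalence. Then the following
conditions are equivalent.
\begin{enumerate}
\item\label{stepA} $S$ is acyclic.
\item\label{stepB} $G_0(S)$ is one-dimensional.
\item\label{stepC} $\#S(k)=q^d$.
\end{enumerate}
\end{prop}

\begin{proof}
If $d=0$, then $S=\spec k$, so we assume that $d\geq1$. Condition~\eqref{stepA}
implies~\eqref{stepB}, and it implies~\eqref{stepC} by Lemma~\ref{trace}.

\medskip\noindent
$\mathbf{1^\circ}$ We have $K(S)\simeq\QQ$ by~\ref{charp}. Let $\widetilde G$
be the cofibre of $\epsilon\colon K(S)\to G(S)$. The localization sequences and
the assumption on $V$ show that $\widetilde G$ is also the cofibre of
$\epsilon\colon K^o(S)\to G(k)$. By Theorem~\ref{duality} with $\kappa=k$, the
latter map is dual to the former. Hence
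$\widetilde G\simeq\Sigma\widetilde G^\vee$, which means that
\[
\pi_n\widetilde G\cong\hom_\QQ(\pi_{1-n}\widetilde G,\QQ)\quad\text{for all $n$.}
\]
Since $[\OO_S]\neq0$, we have $\pi_0\widetilde G=G_0(S)/\QQ[\OO_S]$ and
$\pi_n\widetilde G=G_n(S)$ for $n\neq0$. As $G_n(S)$ vanishes for $n<0$, it
follows that
\begin{equation}\label{twodegrees}
G_n(S)=0\ \text{ for $n\geq2$}\qquad\text{and}\qquad\dim G_1(S)=\dim G_0(S)-1 .
\end{equation}
In particular, \eqref{stepB} implies~\eqref{stepA}.

\medskip\noindent
$\mathbf{2^\circ}$ Choose a Veronese subring $A'$ of $A$ that is generated in a
single degree. Let $L$ be the corresponding very ample line bundle on
$D=\Proj A$, and set $\LL=\spec_D\bigoplus_{n\geq0}L^n$. The punctured spectrum
$V'$ of $A'$ is the complement of the zero section in $\LL$. By localization and
homotopy invariance, there is a fibre sequence
\[
G(D)\overset{h}{\longrightarrow}G(D)\longrightarrow G(V'),
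\]
where $h$ is multiplication by the nilpotent element $1-[L]$ of $K_0(D)$. We
claim that $G_n(D)=0$ for $n>0$.

The class of the vertex in $G_0(S)$ is zero. Indeed, a positive multiple of it
is the class of a homogeneous curve cut by a homogeneous non-zero-divisor of
positive degree. By Lemma~\ref{veronese}, localization and~\eqref{twodegrees},
we obtain
\[
G_0(V')\cong G_0(S),\qquad\dim G_1(V')=\dim G_0(V'),\qquad
G_n(V')=0\ \text{ for $n\geq2$.}
\]
The cokernel of $h$ on $G_n(D)$ embeds in $G_n(V')$, and $h$ is nilpotent. So
$G_n(D)$ is finite-dimensional for all $n$ and is zero for $n\geq2$. The kernel
and cokernel of $h$ on $G_0(D)$ thus have the same dimension, namely
$\dim G_0(V')$. In the exact sequence
\[
0\to\coker\big(h\mid G_1(D)\big)\to G_1(V')\to\ker\big(h\mid G_0(D)\big)\to0,
\]
the last two terms therefore have equal dimension. Hence $h$ is surjective on
$G_1(D)$, and $G_1(D)=0$. This proves the claim.

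\medskip\noindent
$\mathbf{3^\circ}$ Set $b_j=\dim A_j(D)$. By $\mathbf{2^\circ}$, both $G(D)$ and
$G(\LL)$ are concentrated in degree zero, and $A_{j+1}(\LL)\cong A_j(D)$. The
equivalence of Lemma~\ref{veronese} commutes with $F_*$. Hence
Lemma~\ref{trace} gives
\[
\#S(k)=1+T_1(V')=1+T_1(\LL)-T_1(D)=1+(q-1)\sum_{j=0}^{d-1}b_jq^j .
\]
Each $b_j$ in this sum is at least one, since $D$ is projective of dimension
$d-1$. So~\eqref{stepC} forces all of them to equal one, and then
$\dim G_0(D)=d$. The classes $h^i[\OO_D]$ with $0\leq i<d$ have Hilbert
polynomials of distinct degrees, so they form a basis of $G_0(D)$. Consequently
$G_0(S)\cong G_0(D)/hG_0(D)$ is one-dimensional. Thus \eqref{stepC}
implies~\eqref{stepB}.
\end{proof}

\begin{defi}\label{stratified}
Let $\cX$ be a Cohen--Macaulay $k$-variety with a finite partition into locally
closed subvarieties $C_y$. Write $y\leq z$ when $C_y$ lies in the closure of
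$C_z$. We say that $\cX$ is \emph{linearly stratified} if the following hold
for each $y$.
\begin{itemize}
\item The stratum $C_y$ is isomorphic to an open subset of an affine space, and
it has a $k$-rational point.
\item There are a linear cone $S_y$, an open set $U_y$ with
$C_y\subseteq U_y\subseteq\bigcup_{z\geq y}C_z$, and an isomorphism
$U_y\cong S_y\times C_y$ that identifies $C_y$ with $\{o\}\times C_y$.
\end{itemize}
We call $R$ a \emph{local ring of $\cX$ along $C_y$} if it is equipped with a
flat morphism $\spec R\to\cX$ with regular fibres that sends $\mmm$ into $C_y$.

For example, $R$ may be the local ring of $\cX_\kappa$ at any point over $C_y$,
for any field $\kappa\supseteq k$, or the completion of such a ring. Every local
ring $R$ of $\cX$ along $C_y$ is Cohen--Macaulay, and each localization $R_\ppp$
is a local ring of $\cX$ along $C_z$ for some $z\geq y$.
\end{defi}

\begin{lemm}\label{model}
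A local ring $R$ of $\cX$ along $C_y$ is modelled on the linear cone
$S_y\times\Aff^m$ for some $m$, compatibly with the morphism $\spec R\to S_y$.
In particular, $R$ is Poincar\'e if and only if $S_y$ is acyclic.
\end{lemm}

\begin{proof}
Write $S_y=\spec A$, and let $\mathfrak o$ be the irrelevant ideal. The ring $R$
is flat over $A$, and $R/\mathfrak oR$ is regular because it is flat over $C_y$
with regular fibres. Choose a coefficient field $\kappa$ of $\widehat R$. It
contains the finite field $k$. Choose also elements $t_1,\dots,t_m$ that lift a
regular system of parameters of $R/\mathfrak oR$. These choices define a
surjection from the completion of $A_\kappa[t_1,\dots,t_m]$ onto $\widehat R$,
and it is bijective modulo $\mathfrak o$. Since $\widehat R$ is flat over $A$,
the kernel $J$ satisfies $J=\mathfrak oJ$, so $J=0$. The last assertion follows
from Theorem~\ref{duality} and the homotopy invariance of $G$.
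\end{proof}

\begin{theo}\label{main}
Let $\cX$ be a linearly stratified variety, and let $R$ be a local ring of $\cX$
along $C_y$. Let $M$ range over the $R$-modules of finite length and finite
projective dimension. The following conditions are equivalent.
\begin{enumerate}
\item\label{Mvan} $R$ satisfies vanishing.
\item\label{Mmod} $\chi(M,N)=0$ for all $M$ and all modules $N$ with
$\dim N<\dim R$.
\item\label{Mneg} $\chi(M,N)\geq0$ for all $M$ and all modules $N$.
\item\label{Mchow} $A_j(S_y)=0$ for all $j<\dim S_y$.
\item\label{Macyc} $S_z$ is acyclic for all $z\geq y$.
\item\label{Mcount} $\#S_z(\FF_{q^e})=q^{e\dim S_z}$ for all $z\geq y$ and all
$e\geq1$.
\item\label{Mpoin} $\epsilon\colon K_0^\XXX(R)\to G_0(\XXX)$ is bijective for
every closed subset $\XXX$ of $\spec R$.
\end{enumerate}
\end{theo}

\begin{proof}
It is clear that \eqref{Mvan} implies~\eqref{Mmod}. By Lemma~\ref{trace},
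\eqref{Macyc} implies~\eqref{Mcount}.

\medskip\noindent
$\mathbf{1^\circ}$ \emph{\eqref{Mmod} implies \eqref{Mchow}.} Write
$S_y=\spec A$, and suppose that~\eqref{Mchow} fails. Then there is a non-zero
prime $\qqq$ of $A$ with $[A/\qqq]\neq0$ in
$G_0(S_y)\cong G_0(S_y\times\Aff^m)$. Lemma~\ref{model} and
Theorem~\ref{duality} provide a class $\alpha\in K_0^\mmm(R)$ with
$\chi(\alpha,R/\qqq R)\neq0$. Since $R$ is Cohen--Macaulay, $\alpha$ is a linear
combination of classes of modules $M$, and one of these has
$\chi(M,R/\qqq R)\neq0$. By flatness, $\qqq R$ contains a non-zero-divisor, so
$\dim R/\qqq R<\dim R$. Thus~\eqref{Mmod} fails.

\medskip\noindent
$\mathbf{2^\circ}$ \emph{If \eqref{Mchow} holds, then $G_0(S_z)$ is
one-dimensional for all $z\geq y$.} The generic point $\eta$ of $C_z$ lies in
$U_y$. Since $C_y$ is open in an affine space, the pull-back maps
\[
G_0(S_y)\longrightarrow G_0(U_y)\longrightarrow G_0(\OO_{\cX,\eta})
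\]
are surjective. So $G_0(\OO_{\cX,\eta})$ is spanned by the class of the ring,
and every torsion module has class zero. Hence $\OO_{\cX,\eta}$
satisfies~\eqref{Mmod}. It is a local ring of $\cX$ along $C_z$, so
$\mathbf{1^\circ}$ applies to it and gives the assertion.

\medskip\noindent
$\mathbf{3^\circ}$ \emph{Each of \eqref{Mchow} and \eqref{Mcount} implies
\eqref{Macyc}.} We use descending induction on $z\geq y$, so assume that
$S_{z'}$ is acyclic for all $z'>z$. Set $V=S_z\setminus\{o\}$. Every point of
$V\times C_z=U_z\setminus C_z$ lies in a stratum $C_{z'}$ with $z'>z$. By
Lemmas~\ref{model} and~\ref{global}, the map
\[
\epsilon\colon K(V\times C_z)\longrightarrow G(V\times C_z)
\]
is an equivalence. A rational point of $C_z$ gives a section of the projection
$V\times C_z\to V$. The projection and the section both have finite
Tor-dimension, so derived pull-back along them acts compatibly on $K$ and on
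$G$. It follows that $\epsilon\colon K(V)\to G(V)$ is a retract of an
equivalence, and hence is an equivalence. Proposition~\ref{step} now shows that
$S_z$ is acyclic, using either $\mathbf{2^\circ}$ or the case $e=1$
of~\eqref{Mcount}.

\medskip\noindent
$\mathbf{4^\circ}$ \emph{\eqref{Macyc} implies \eqref{Mvan} and \eqref{Mpoin}.}
By Lemma~\ref{model}, every localization $R_\ppp$ is Poincar\'e. Now apply
Proposition~\ref{poincarevan} and Lemma~\ref{global}.

\medskip\noindent
$\mathbf{5^\circ}$ \emph{\eqref{Mpoin} implies \eqref{Mneg}, which implies
\eqref{Mmod}.} Under~\eqref{Mpoin}, the class of $M$ in $K_0^\mmm(R)$ is a
non-negative multiple of the class of the Koszul complex on a system of
parameters. So $\chi(M,N)$ is a non-negative multiple of the multiplicity of
this system on $N$, and~\eqref{Mneg} follows.

Assume~\eqref{Mneg}, and let $N$ be a module with $\dim N<\dim R$. Then $N$ is
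killed by a non-zero-divisor $f$, and there is an exact sequence
\[
0\to N'\to(R/fR)^n\to N\to0 .
\]
Since $[R/fR]=0$ in $G_0(R)$, we have $\chi(M,N)+\chi(M,N')=0$. Both terms are
non-negative, so both are zero.
\end{proof}

\begin{rema}
By~\cite[Propositions~7.4 and~7.9]{FH}, the conditions of Theorem~\ref{main}
are also equivalent to self-duality of $R$, and to the identity
$\chi(X,Y)=(-1)^{\codim(\supp X)}\xi(X,Y)$ between the intersection multiplicity
and the Euler form. When they hold, condition~\eqref{Mpoin} extends $\chi$ to a
rational-valued multiplicity for any two modules whose supports meet only in
$\mmm$, with no assumption on projective dimension. The proof of
Proposition~\ref{poincarevan} shows that this extension satisfies vanishing too.
\end{rema}

\section{Schubert varieties and toric varieties}

\subsection{Schubert varieties}\label{flags}
Let $\bG$ be a split reductive group over $k$ with opposite Borel subgroups
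$\bB$ and $\bB^-$. For an element $x$ of the Weyl group, set
\[
C_x=\bB x\bB/\bB\cong\Aff^{\ell(x)}\qquad\text{and}\qquad C^x=\bB^-x\bB/\bB .
\]
The Schubert variety $\cX_w$ is the closure of $C_w$. It is the union of the
cells $C_x$ with $x\leq w$ in the Bruhat order, and it is
Cohen--Macaulay~\cite{ramanathan}. For $x\leq w$, set
\[
U_x=\cX_w\cap x\bB^-\bB/\bB\qquad\text{and}\qquad S_{x,w}=\cX_w\cap C^x .
\]
We use the following classical facts.
\begin{itemize}
\item The open set $U_x$ contains $C_x$ and meets only the cells $C_z$ with
$z\geq x$. There is an isomorphism $U_x\cong S_{x,w}\times C_x$ that identifies
$U_x\cap C_z$ with $(C^x\cap C_z)\times C_x$; see~\cite[Appendix]{KL}. In
particular, $S_{x,w}$ is integral of dimension $\ell(w)-\ell(x)$. A suitable
regular cocharacter contracts $C^x$ to the point $x\bB$, so $S_{x,w}$ is a cone.
\item Deodhar~\cite{deodhar} decomposes $C^x\cap C_z$ into products of affine
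spaces and split tori. The pieces can be ordered so that the union of each
initial segment is closed; see also~\cite{dudas}. Hence $C^x\cap C_z$ is linear,
and so is $S_{x,w}$.
\item The number of $\FF_{q^e}$-points of $C^x\cap C_z$ is the value at $q^e$ of
the polynomial $R_{x,z}$ of~\cite{KL}. The Kazhdan--Lusztig polynomials are
determined by $P_{w,w}=1$, the bound $\deg P_{x,w}<\frac12(\ell(w)-\ell(x))$ for
$x<w$, and the identities
\begin{equation}\label{KLidentity}
t^{\ell(w)-\ell(x)}P_{x,w}(t^{-1})=\sum_{x\leq z\leq w}R_{x,z}(t)P_{z,w}(t).
\end{equation}
\item One has $P_{x,w}=1$ if and only if $P_{z,w}=1$ for all $z$ with
$x\leq z\leq w$; see~\cite{irving,carrell}. By~\cite[Theorem~A2]{KL}, this holds
if and only if $\cX_w$ is \emph{rationally smooth} along $C_x$. This means that
the local $\ell$-adic cohomology groups at all points of a neighbourhood are
those of a smooth variety of the same dimension.
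\end{itemize}
The first two facts show that $\cX_w$ is linearly stratified by its cells.

\begin{theo}\label{schubert}
Let $\kappa$ be any field of characteristic $p$. Let $R$ be the local ring of a
Schubert variety $\cX_w$ over $\kappa$ at a point of the cell indexed by $x$, or
the completion of this ring. The following conditions are equivalent.
\begin{enumerate}
\item $R$ satisfies vanishing.
\item $\chi(M,N)\geq0$ for all modules $M$ and $N$ such that $M$ has finite
length and finite projective dimension.
\item $P_{x,w}=1$.
\item $\cX_w$ is rationally smooth at the point.
\end{enumerate}
\end{theo}

\begin{proof}
Apply Theorem~\ref{main} with $k=\FF_p$. It shows that each of the first two
conditions is equivalent to the polynomial identities
\[
\sum_{z\leq u\leq w}R_{z,u}(t)=t^{\ell(w)-\ell(z)}\qquad\text{for all $z$ with $x\leq z\leq w$.}
\]
These identities say that the constant polynomials $P_{z,w}=1$, for
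$x\leq z\leq w$, solve the system~\eqref{KLidentity}. They also satisfy the
degree bound, and the solution is unique. The last fact in~\ref{flags} completes
the proof.
\end{proof}

\begin{rema}
The theorem also holds in a partial flag variety, provided that $x$ and $w$ are
taken to be maximal coset representatives. Indeed, such a Schubert variety is
linearly stratified with the same cones $S_{x,w}$, and
condition~\eqref{Mchow} of Theorem~\ref{main} depends only on the cone. This
covers the rings defined by minors of a generic or generic symmetric matrix and
by Pfaffians of a generic alternating matrix. In type $A$, rationally smooth
points are smooth~\cite{deodharA}. Among the local rings of Schubert varieties
of type $A$, vanishing therefore characterizes the regular ones.
\end{rema}

\subsection{The cohomology ring}
The classes $\sigma^v$ of the closures of the cells $C^v$ form a basis of the
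Chow ring $A^*(\bG/\bB)$. It is dual to the basis of classes $[\cX_u]$. Let
$H(w)$ be the quotient of $A^*(\bG/\bB)$ by the span of the $\sigma^v$ with
$v\not\leq w$. This graded ring is dual, as a module, to $A_*(\cX_w)$. After
doubling degrees, it is the rational cohomology ring of the complex Schubert
variety indexed by $w$.

\begin{theo}\label{socle}
Let $R$ be the completed local ring of $\cX_w$ at the point $C_e$, where $e$ is
the identity of the Weyl group, over a field algebraic over $\FF_p$. Then
$\GP(\mmm)^{(i)}$ is isomorphic to the part of degree $\ell(w)-i$ of the socle
of $H(w)$.
\end{theo}

\begin{proof}
The cone $S=S_{e,w}$ is open in $\cX_w$. Its complement is filtered by closed
subsets whose successive differences are the varieties $C^v\cap C_u$ with
$e<v\leq u\leq w$. By~\ref{flags}, the product of $C^v\cap C_u$ with an affine
space is open in the affine space $C_u$. So $C^v\cap C_u$ is irreducible, and
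its Chow group is spanned by its fundamental class. Its closure is the
intersection of $\cX_u$ with the closure of $C^v$, and this intersection has the
expected dimension. The class of the closure is therefore a positive multiple of
$\sigma^v\cap[\cX_u]$. The localization sequence for Chow groups now gives
\[
A_*(S)\cong A_*(\cX_w)\Big/\sum_{v>e}\sigma^v\cap A_*(\cX_w).
\]
The dual of the right-hand side is the set of elements of $H(w)$ killed by all
$\sigma^v$ with $v>e$, and this is the socle. Now apply
Corollary~\ref{grotspace}.
\end{proof}

\begin{theo}\label{toric}
Let $R$ be the local ring of a normal toric variety over a field of
characteristic $p$, at a point of the orbit corresponding to a cone $\sigma$ of
the fan, or the completion of this ring. Then $R$ satisfies vanishing if and
only if $\sigma$ is simplicial. If $\sigma$ is not simplicial, there are modules
$M$ and $N$ with $\chi(M,N)<0$ such that $M$ has finite length and finite
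projective dimension.
\end{theo}

\begin{proof}
The toric variety is defined over $k=\FF_p$, and it is
Cohen--Macaulay~\cite{hochster}. The affine open set attached to $\sigma$ is the
product of the orbit, which is a split torus, and an affine toric variety
$S_\sigma$ with a fixed point. The latter is a cone, and its orbit decomposition
shows that it is linear. Thus Theorem~\ref{main} applies.

Set $d=\dim\sigma$. If $\sigma$ is not simplicial, it has more than $d$ rays.
The divisor class group of $S_\sigma$ then has positive rank, so
$A_{d-1}(S_\sigma)\neq0$ and condition~\eqref{Mchow} fails. If $\sigma$ is
simplicial, then counting orbits gives
\[
\#S_\sigma(\FF_{q^e})=\sum_{i=0}^d\binom di(q^e-1)^{d-i}=q^{ed}.
\]
The same count applies to every face of $\sigma$, so condition~\eqref{Mcount}
holds.
\end{proof}

\section{Beyond linear cones}

Rational smoothness is not necessary for vanishing in general. The cone over an
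elliptic curve is not rationally smooth, but it satisfies vanishing because it
has dimension two~\cite[Proposition~5.4]{FH}. One may still ask whether
Theorem~\ref{duality}\eqref{dualityA} holds, with $\kappa=k$, for all cones.

Beilinson conjectured that rational and numerical equivalence agree, with
rational coefficients, on every smooth projective variety over a finite field.
The next proposition shows that a positive answer to the question would prove
this conjecture. The implication from \eqref{Bnum} to~\eqref{Bdet} is due to
Roberts and Srinivas~\cite{RS}; see also~\cite{kurano}.

\begin{prop}\label{beilinson}
Let $S$ be the affine cone over a smooth projective $k$-variety
$D\subseteq\PP^n$. The following conditions are equivalent.
\begin{enumerate}
\item\label{Bdet} For every non-zero $\beta\in G_0(S)$ there is an
$\alpha\in K_0^o(S)$ with $\chi(\alpha,\beta)\neq0$.
\item\label{Bnum} Rational and numerical equivalence agree on $D$, with rational
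coefficients.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho\colon\LL\to S$ be the blow-up of the vertex, let $\pi\colon\LL\to D$
be the projection, and set $h=1-[\OO_D(1)]$. As in the proof of
Proposition~\ref{step}, the map $\delta\mapsto\rho_*\pi^*\delta$ identifies
$K_0(D)/hK_0(D)$ with $G_0(S)$.

Since $\LL$ is regular, $K_0^D(\LL)\cong K_0(D)\cong K_0(\LL)$, and the map
$K_0^D(\LL)\to K_0(\LL)$ is multiplication by $h$. The map $K_0^o(S)\to K_0(S)$
is zero. Hence $K_0^o(S)$ and $\ker h$ are both quotients of
$K_1(S\setminus\{o\})=K_1(\LL\setminus D)$, and $\rho^*$ maps the first onto the
second. The projection formula gives
\[
\chi(\alpha,\rho_*\pi^*\delta)=\chi(D,\rho^*\alpha\cdot\delta).
\]
Thus~\eqref{Bdet} says that $(\ker h)^\perp=hK_0(D)$ for the pairing
$\chi(D,-\cdot-)$ on $K_0(D)$.

Let $\mathcal N$ be the radical of this pairing. The quotient
$\overline K=K_0(D)/\mathcal N$ is finite-dimensional, and the Riemann--Roch
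theorem shows that~\eqref{Bnum} is equivalent to $\mathcal N=0$. Since $h$ is
self-adjoint, \eqref{Bnum} implies~\eqref{Bdet}.

Conversely, assume~\eqref{Bdet}. The image of $\ker h$ in $\overline K$ has
orthogonal complement $h\overline K$, so it is the whole kernel of $h$ on
$\overline K$. Every $\delta\in\mathcal N$ is orthogonal to $\ker h$, so
$\delta=h\delta'$ for some $\delta'$. The image of $\delta'$ in $\overline K$ is
killed by $h$. After subtracting an element of $\ker h$, we may therefore assume
that $\delta'\in\mathcal N$. Hence $\mathcal N=h\mathcal N$, and $\mathcal N=0$
because $h$ is nilpotent.
\end{proof}

\end{document}
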